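\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\p}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}

\title{On the Prime Number Theorem for Symmetric-Square, Exterior-Square and Asai $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the prime number theorem for the twisted symmetric-square and exterior-square $L$-functions of an arbitrary cuspidal representation of $GL_n$ over a number field. We also show that their Euler products converge in the closed half plane $\Re(s)\geq 1$, away from the possible pole. No hypothesis towards the Ramanujan conjecture is made. The proof compares their zeros with those of Rankin--Selberg $L$-functions and removes the prime powers by averaging over Kummer characters. The same results are then obtained for the Asai $L$-function.
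\end{abstract}

\section{Introduction}

Fix a number field $F$, an integer $n\geq2$, and a unitary cuspidal automorphic representation $\pi$ of $GL_n(\A_F)$ whose central character is trivial on the positive reals. Write $A_\p\in GL_n(\mathbb{C})$ for its Satake parameter at an unramified prime $\p$. The Rankin--Selberg square of $\pi$ factors as
\begin{equation}\label{factor}
L^S(s,\pi\times\pi)=L^S(s,\pi,\Sym^2)\,L^S(s,\pi,\wedge^2).
\end{equation}
When $\pi$ is self-dual, exactly one factor has a pole at $s=1$. One calls $\pi$ orthogonal if it is the first, and symplectic if it is the second. Put $\nu(\pi)=1$, $-1$ or $0$ according as $\pi$ is orthogonal, symplectic or not self-dual. The Sato--Tate conjecture and the Frobenius--Schur formula predict that
\begin{equation}\label{FS}
\sum_{\N\p\leq x}\tr(A_\p^2)\log\N\p=\nu(\pi)\,x+o(x).
\end{equation}
This is the difference of the prime number theorems for the two factors in (\ref{factor}). The mean value of $\tr(A_\p^2)$ governs the symmetry type of the quadratic twists of $\pi$ \cite{Rub} and the behavior of the Euler product of $L(s,\pi)$ at the center \cite{Con}.

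For the left side of (\ref{factor}) the theory is in good shape. Jacquet and Shalika \cite{JS} proved that Rankin--Selberg Euler products converge absolutely for $\Re(s)>1$. Harcos and Thorner \cite{HaT} proved the prime number theorem over prime powers, saving any power of $\log x$. Humphries and Thorner \cite{HuT} obtained a positive level of distribution for $\pi\times\tilde\pi$. Jiang \cite{Jia} proved Hypothesis H of Rudnick and Sarnak in a strong form, which allows one to pass from prime powers to primes. For $n\leq4$ the separate factors can be handled as well, because $\wedge^2\pi$ is automorphic \cite{Kim}; see also \cite{Bru}.

These arguments depend on a majorant with nonnegative coefficients, and for $n\geq5$ no suitable majorant is known for either factor. Indeed, Kim and Sarnak \cite[Appendix 2]{Kim} take the absolute convergence of $L(s,\pi,\Sym^2)$ in $\Re(s)>1$ as a hypothesis. Jiang's theorem, together with Cauchy's inequality, bounds the sum in (\ref{FS}) only by $x^{3/2-1/(n^2+1)+\varepsilon}$. It bounds the contribution of the squares of primes to the explicit formula for either factor only by $x^{5/4-1/(n^2+1)+\varepsilon}$. Both bounds exceed the expected main term by a power of $x$. To our knowledge, neither (\ref{FS}) nor the convergence of the two Euler products in $\Re(s)>1$ has been proved for general $\pi$ for any $n\geq5$.

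We prove both statements for all $n$, $F$ and $\pi$, and for all twists by idele class characters. The prime number theorem holds with error $O_A(x(\log x)^{-A})$ and with a positive level of distribution (Theorem \ref{main}, Corollaries \ref{indicator} and \ref{BV}). The Euler products converge for $\Re(s)\geq1$, and Mertens' formula holds at the pole (Theorem \ref{euler}). The partial sums of the Dirichlet coefficients satisfy an asymptotic formula with a power saving (Theorem \ref{series}). Our products and sums are ordered by norm. We do not prove absolute convergence, which remains open.

In Section 2, we state these results and collect the facts we need. Chief among them is the holomorphy of the twisted exterior-square and symmetric-square $L$-functions, due to Belt \cite{Belt} and Takeda \cite{Tak}. It implies that every zero of one factor is a zero of the product. In Section 3, we use this to transfer the zero density estimate of \cite{HuT} and the zero-free region of \cite{HaT} to each factor. The density estimate lets us use a sharp cutoff in the explicit formula, with no bound for the coefficients in short intervals.

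In Section 4, we remove the prime powers. Characters of order $\ell$ are also used to detect $\ell$-th powers in Heath-Brown's square sieve \cite{HB} and in the power sieve applied by Jiang \cite{Jia}. Those sieves require nonnegative weights, whereas we must retain cancellation. We therefore average the explicit formula itself over a family of Kummer characters whose conductors are much larger than $x$. In Section 5, we deduce the main theorems. In Section 6, we treat the Asai $L$-function and determine the mean value of Hecke eigenvalues over the inert primes of a quadratic extension.

\section{General Considerations}

\subsection{Statement of the Main Results}

Call a unitary cuspidal representation, or a unitary idele class character, \emph{normalized} if its central character is trivial on the diagonally embedded positive reals. This can always be arranged by an imaginary shift of $s$. Let $\pi$ be as above and let $\eta$ be a normalized idele class character of $F$. Let $S$ be a finite set of places containing the archimedean places, the primes dividing twice the discriminant of $F$, and the primes at which $\pi$ or $\eta$ ramifies. The letter $\p$ always denotes a prime outside $S$. Let $r$ be $\Sym^2$ or $\wedge^2$, let $d$ be its dimension, and set
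$$B_\p=\eta(\p)\,r(A_\p).$$

Let $\X$ be the group of idele class characters of $F$ of finite order that are unramified at the finite places of $S$. Write $q_\chi$ for the norm of the conductor of $\chi$, and put $\X(Q)=\{\chi\in\X:q_\chi\leq Q\}$. Then $|\X(Q)|\ll Q^2$. We set $\chi(\p)=0$ when $\chi$ ramifies at $\p$, and let $S_\chi$ be the union of $S$ with these primes. Define
$$L(s,\chi)=L^{S_\chi}(s,\pi,r\otimes\eta\chi)=\prod_{\p}\det\bigl(1-\chi(\p)B_\p\N\p^{-s}\bigr)^{-1}.$$
Let $e_\chi=1$ if $L(s,\chi)$ has a pole at $s=1$, and $e_\chi=0$ otherwise. For $k\geq1$, put
$$\theta_k(x,\chi)=\sum_{\N\p^k\leq x}\chi(\p)^k\tr(B_\p^k)\log\N\p,\qquad \psi(x,\chi)=\sum_{k\geq1}\theta_k(x,\chi).$$
We omit $\chi$ from the notation when it is trivial. Throughout, $x\geq2$. Implied constants may depend on $F$, $\pi$, $\eta$ and $S$, but never on $\chi$ or $x$.

\begin{thm}\label{main}
There is a $\delta>0$, depending only on $n$ and $[F:\Q]$, such that for every $A>0$,
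$$\sum_{\chi\in\X(x^\delta)}q_\chi^{-1/2}\,\bigl|\theta_1(x,\chi)-e_\chi x\bigr|\ll_A\frac{x}{(\log x)^A}.$$
In particular, $\sum_{\N\p\leq x}\tr(B_\p)\log\N\p=ex+O_A(x(\log x)^{-A})$. The implied constants are ineffective.
\end{thm}

\begin{thm}\label{euler}
Put $\Pi_x(s)=\prod_{\N\p\leq x}\det(1-B_\p\N\p^{-s})^{-1}$. As $x\to\infty$, we have $\Pi_x(s)\to L(s)$ uniformly on compact subsets of $\Re(s)\geq1$ which contain no pole of $L(s)$. If $e=1$, then
$$\Pi_x(1)\sim \exp(\gamma_0)\Bigl(\Res_{s=1}L(s)\Bigr)\log x,$$
where $\gamma_0$ is Euler's constant.
\end{thm}

\begin{thm}\label{series}
Write $L(s)=\sum_{\mathfrak a}\lambda(\mathfrak a)\N\mathfrak a^{-s}$. There is a $\delta'>0$ such that
$$\sum_{\N\mathfrak a\leq x}\lambda(\mathfrak a)=x\Res_{s=1}L(s)+O(x^{1-\delta'}).$$
\end{thm}

\subsection{Preliminary Facts}

Let $L^\flat(s,\chi)$ be defined like $L(s,\chi)$, with $\Sym^2$ and $\wedge^2$ interchanged. Set
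$$\kappa=1-\frac{2}{n^2+1}.$$
For the sake of Section 6, we state the next proposition in terms of an extension $E/F$ of degree at most two and normalized cuspidal representations $\pi_1,\pi_2$ of $GL_n(\A_E)$, all unramified outside $S$. At present $E=F$, $\pi_1=\pi$ and $\pi_2=\pi\otimes\eta$. We write $\chi_E=\chi\circ\N_{E/F}$.

\begin{prop}\label{facts}
The following hold for every $\chi\in\X$.
\begin{itemize}
\item[(a)] The eigenvalues of $B_\p$ have absolute value at most $\N\p^\kappa$.
\item[(b)] The functions $s(s-1)L(s,\chi)$ and $s(s-1)L^\flat(s,\chi)$ are entire of finite order. Neither $L(s,\chi)$ nor $L^\flat(s,\chi)$ vanishes at $s=1$.
\item[(c)] $L(s,\chi)L^\flat(s,\chi)=L^{S_\chi}(s,\pi_1\times(\pi_2\otimes\chi_E))$.
\item[(d)] There is a functional equation
$$L(s,\chi)=\overline{L(1-\bar s,\chi)}\prod_{v\in S_\chi}\gamma_v(s,\chi_v).$$
At archimedean places, $\gamma_v$ is the Artin factor. At finite $v\in S$, it is a rational function of $\chi_v(\varpi_v)\N v^{-s}$ whose coefficients do not depend on $\chi$. At $\p\in S_\chi\setminus S$, it is the product of the Tate factors $\gamma(s,\mu_j\chi_\p)$, $1\leq j\leq d$, where the $\mu_j$ are unramified and the $\mu_j(\varpi_\p)$ are the eigenvalues of $B_\p$.
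\end{itemize}
\end{prop}

\begin{proof}
Part (a) follows from the bound of Luo, Rudnick and Sarnak \cite{LRS}, and (c) is an identity of Euler factors. The holomorphy in (b) is \cite[Theorems 5.2 and 6.2]{Belt} for $\wedge^2$ and the main theorem of \cite{Tak} for $\Sym^2$. The nonvanishing is proved in \cite{Sh97}. Both functions are Langlands--Shahidi $L$-functions for Siegel parabolic subgroups of general spin groups. They therefore have finite order by \cite{GL}. Part (d) is \cite[Theorem 3.5]{Sh90}, for the standard additive character of $\A_F/F$; its last assertion is the multiplicativity of the $\gamma$-factors.
\end{proof}

Sections 3, 4 and 5 use no property of $B_\p$ other than Proposition \ref{facts}. They also use two theorems on the zeros $\rho=\beta+i\gamma$ of Rankin--Selberg $L$-functions over $E$. Here $C(\cdot)$ is the analytic conductor, and zeros are counted with multiplicity.

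\begin{prop}[Humphries--Thorner {\cite[Theorem 1.1]{HuT}}]\label{HuT}
Let $\mathcal S$ be a set of normalized cuspidal representations $\pi'$ of $GL_n(\A_E)$ with $C(\pi')\leq R$. For $0\leq\sigma\leq1$, $T\geq1$ and $\varepsilon>0$, the total number of zeros of the functions $L(s,\pi_1\times\pi')$, $\pi'\in\mathcal S$, with $\beta\geq\sigma$ and $|\gamma|\leq T$ is
$$\ll_\varepsilon\Bigl(|\mathcal S|^4\bigl(C(\pi_1)RT^{[E:\Q]}\bigr)^{6.15n^2}\Bigr)^{1-\sigma+\varepsilon}.$$
\end{prop}

\begin{prop}[Harcos--Thorner {\cite[Theorem 1.1]{HaT}}]\label{HaT}
For every $\varepsilon>0$ there is a $c=c(\pi_1,\pi_2,\varepsilon)>0$ such that, for all unitary idele class characters $\omega$ of $E$, we have $L(\sigma,\pi_1\times(\pi_2\otimes\omega))\neq0$ whenever $\sigma\geq1-c\,C(\omega)^{-\varepsilon}$.
\end{prop}

In Lemma \ref{zeros} we will fix a number $\sigma_0<1$, depending only on $n$ and $[F:\Q]$. The main step towards our theorems is the following estimate, which is proved in Section 4.

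\begin{prop}\label{powers}
For $\chi\in\X(x)$, we have
$$\sum_{k\geq2}|\theta_k(x,\chi)|\ll x^{\sigma_0}(\log x)^2.$$
\end{prop}

\section{The Zeros}

\subsection{Two Lemmas on Zeros}

\begin{lem}\label{zeros}
There is a $\sigma_0$ with $(1+\kappa)/2\leq\sigma_0<1$, depending only on $n$ and $[F:\Q]$, for which the following hold. Let $\ZZ(\chi)$ be the multiset of zeros of $L(s,\chi)$ with $\beta>\sigma_0$.
\begin{itemize}
\item[(a)] For $Q,T\geq1$, we have $\sum_{\chi\in\X(Q)}\#\{\rho\in\ZZ(\chi):|\gamma|\leq T\}\ll(QT)^{1/8}$.
\item[(b)] For every $\varepsilon>0$ there is a $c>0$ such that $\beta\leq1-c\,(q_\chi(1+|\gamma|))^{-\varepsilon}$ for all $\chi\in\X$ and $\rho\in\ZZ(\chi)$.
\item[(c)] If $e_\chi=1$, then $q_\chi=1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\rho$ be a zero of $L(s,\chi)$ with $\beta>\kappa$. By Proposition \ref{facts}(b), $\rho\neq1$ and $L^\flat(s,\chi)$ is holomorphic at $\rho$. The local Rankin--Selberg factors have neither zeros nor poles in $\Re(s)>\kappa$, even at ramified primes \cite{LRS,MS}. By Proposition \ref{facts}(c), $\rho$ is therefore a zero of $L(s,\pi_1\times(\pi_2\otimes\chi_E))$ of at least the same order. Part (b) now follows from Proposition \ref{HaT}, with $\omega=\chi_E|\cdot|^{i\gamma}$.

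If $\chi$ ramifies at $\p$, then $\chi_E$, and hence $\pi_2\otimes\chi_E$, ramifies above $\p$. This has two consequences. First, if $e_\chi=1$, then the product in Proposition \ref{facts}(c) has a pole, so that $\pi_2\otimes\chi_E\simeq\tilde\pi_1$ and $q_\chi=1$. This proves (c). Second, if $\pi_2\otimes\chi_E\simeq\pi_2\otimes\chi'_E$, then $\chi/\chi'$ is unramified at all finite places. So the fibers of $\chi\mapsto\pi_2\otimes\chi_E$ are bounded by the narrow class number of $F$.

Apply Proposition \ref{HuT} to the image $\mathcal S$ of $\X(Q)$. We have $|\mathcal S|\ll Q^2$ and may take $R\ll Q^{2n}$. Part (a) follows once $1-\sigma_0$ and $\varepsilon$ are small enough in terms of $n$ and $[F:\Q]$.
\end{proof}

Set
$$Z(\chi)=e_\chi+\sum_{\rho\in\ZZ(\chi)}\frac1{1+|\gamma|}.$$
A dyadic decomposition in $|\gamma|$, with parts (a) and (c), gives
\begin{equation}\label{Zsum}
\sum_{\chi\in\X(Q)}Z(\chi)\ll Q^{1/8}.
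\end{equation}

\begin{lem}\label{local}
Let $f(s)=s(s-1)L(s,\chi)$. There is a constant $C$ such that
\begin{equation}\label{poly}
f(\sigma+it)\ll\bigl(q_\chi(|t|+2)\bigr)^C\qquad(-13\leq\sigma\leq19).
\end{equation}
For real $t$, put $\mathcal L=\log(q_\chi(|t|+2))$. Then $f$ has $O(\mathcal L)$ zeros with $|\rho-3-it|\leq8$, and
$$\frac{f'}{f}(s)=\sum_{|\rho-3-it|\leq8}\frac1{s-\rho}+O(\mathcal L)\qquad(|s-3-it|\leq4).$$
\end{lem}

\begin{proof}
By Proposition \ref{facts}(a), $\log L(s,\chi)\ll1$ for $\Re(s)\geq5/2$. Consider the functional equation on a line $\Re(s)=-b$, with $b\geq13$ large and fixed. There are finitely many possibilities for the archimedean factors, and each has polynomial growth on this line. The factors at finite places of $S$ are bounded there uniformly in $\chi$, since their poles lie on finitely many fixed vertical lines.

If $\p^a$ exactly divides the conductor of $\chi$, with $a\geq1$, then each Tate factor at $\p$ has absolute value $|\mu_j(\varpi_\p)|^a\,\N\p^{a(1/2+b)}$. The product of all these factors is therefore at most $q_\chi^{d(3/2+b)}$ in absolute value. Since $f$ is entire of finite order, (\ref{poly}) follows from the Phragm\'en--Lindel\"of principle.

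We have $|f(3+it)|\gg1$. The remaining assertions follow from Jensen's formula and Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Tit}, applied to the disk $|s-3-it|\leq16$.
\end{proof}

\subsection{An Explicit Formula with Sharp Cutoff}

Put $X=\lfloor x\rfloor+\frac12$ and $h=1/(8X)$, and define
$$V(s)=\frac{X^s}{s}\left(\frac{\sinh hs}{hs}\right)^2.$$
The integral $\frac1{2\pi i}\int_{(3)}V(s)y^{-s}ds$ is the average, over $u_1,u_2\in[-h,h]$, of the characteristic function of the condition $y<X\exp(u_1+u_2)$. Since $|X\exp(u_1+u_2)-X|<\frac12$, for every positive integer $y$ we have
\begin{equation}\label{cutoff}
\frac1{2\pi i}\int_{(3)}V(s)y^{-s}ds=\begin{cases}1&\text{if }y\leq x,\\0&\text{if }y>x.\end{cases}
\end{equation}
Furthermore, $V(1)=x+O(1)$, and for $\frac12\leq\sigma\leq3$,
\begin{equation}\label{Vbound}
V(\sigma+it)\ll x^\sigma w(t),\qquad w(t)=\frac{1}{1+|t|}\min\left(1,\frac{x^2}{t^2}\right).
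\end{equation}

\begin{lem}\label{explicit}
Fix $B>0$. For $\chi\in\X(x^B)$,
$$\psi(x,\chi)-e_\chi x\ll_B x^{\sigma_0}(\log x)^2+\sum_{\rho\in\ZZ(\chi)}\frac{x^\beta}{1+|\gamma|}.$$
In particular, $\psi(x,\chi)\ll_B x^{\sigma_0}(\log x)^2+xZ(\chi)$.
\end{lem}

\begin{proof}
By (\ref{cutoff}), we have the exact identity
$$\psi(x,\chi)=-\frac1{2\pi i}\int_{(3)}\frac{L'}{L}(s,\chi)V(s)\,ds.$$
Note that
\begin{equation}\label{wsum}
\sum_{j\in\mathbb Z}w(j)\log\bigl(q_\chi(|j|+2)\bigr)\ll_B(\log x)^2.
\end{equation}
The function $1/|s|$ is locally integrable in the plane. Lemma \ref{local} and (\ref{wsum}) therefore give
$$\int_{1/2}^{3/4}\int_{\mathbb R}\left|\frac{L'}{L}(\sigma+it,\chi)\right|w(t)\,dt\,d\sigma\ll_B(\log x)^2.$$
Choose $\sigma_1\in[\frac12,\frac34]$, not the real part of a zero, for which the inner integral is $O_B((\log x)^2)$.

We move the contour to $\Re(s)=\sigma_1$. By Lemma \ref{local}, there are arbitrarily large heights, of both signs, at which $L'/L\ll\mathcal L^2$ on the horizontal segments. Their contribution tends to zero by (\ref{Vbound}). Hence
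$$\psi(x,\chi)=e_\chi V(1)-\sum_{\beta>\sigma_1}V(\rho)+O_B\bigl(x^{3/4}(\log x)^2\bigr).$$
By Lemma \ref{local} and (\ref{wsum}), the zeros with $\beta\leq\sigma_0$ contribute $O_B(x^{\sigma_0}(\log x)^2)$. For the others we use $w(\gamma)\leq(1+|\gamma|)^{-1}$. Since $\sigma_0\geq(1+\kappa)/2>\frac34$, the first assertion follows. The second follows because $\beta<1$ on $\ZZ(\chi)$.
\end{proof}

\section{The Prime Powers}

\subsection{A Family of Kummer Characters}

Fix an integer $\ell\geq2$. In this subsection implied constants may depend on $\ell$. Let $K$ be the field obtained by adjoining the $\ell$-th roots of unity to $F$. Put $m=[K:\Q]$, and let $\omega_1,\ldots,\omega_m$ be a $\mathbb Z$-basis of $\mathcal O_K$.

Choose a positive integer $M$, divisible by $\ell$ and by the rational primes below $S$, such that each $a\in1+M\mathcal O_K$ is an $\ell$-th power in $K_\PP$ for all $\PP\mid M$. A sufficiently high power of any integer with these divisibility properties will do. For a positive integer $H$, set
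$$\mathcal A=\Bigl\{1+M\sum_{i=1}^m h_i\omega_i\;:\;h_i\in\mathbb Z,\ 1\leq h_i\leq H\Bigr\}.$$
We write $\mathbb E_a$ for the average over these $H^m$ elements. Note that $1\leq|\N_{K/\Q}a|\ll H^m$ on $\mathcal A$.

For $a\in\mathcal A$, class field theory attaches an idele class character $\tilde\xi_a$ of $K$ to the Galois character $g\mapsto g(a^{1/\ell})/a^{1/\ell}$. It is trivial at the primes dividing $M$. At $\PP\nmid Ma$ it is unramified, and its value is the power residue symbol $(a/\PP)_\ell$. At $\PP\mid a$ its restriction to the units is the tame symbol $u\mapsto(u/\PP)_\ell^{\pm\mathrm{ord}_\PP(a)}$.

Let $\xi_a$ be the restriction of $\tilde\xi_a$ to the ideles of $F$. Then $\xi_a\in\X$. Its conductor is squarefree and divides $\N_{K/F}a$, so that
\begin{equation}\label{cond}
q_{\xi_a}\ll H^m.
\end{equation}

\begin{lem}\label{kummer}
The characters $\xi_a$ have the following properties.
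\begin{itemize}
\item[(a)] For each $\xi\in\X$, the proportion of $a\in\mathcal A$ with $\xi_a=\xi$ is $O(H^{-m/3})$, uniformly in $\xi$.
\item[(b)] For $\chi\in\X$, $\p\nmid M$ and $k\geq1$,
$$\mathbb E_a\,(\chi\xi_a)(\p)^k=\mathbf 1_{\ell\mid k}\,\chi(\p)^k+O\left(\frac1{\N\p}+\frac{\N\p}{H}\right).$$
\end{itemize}
\end{lem}

\begin{proof}
For (a), suppose that $\xi_a=\xi$. Write $|\N_{K/\Q}a|=uv$, where $u$ is the product of the primes dividing this norm exactly once, so that $v$ is squarefull. Let $p\mid u$. Exactly one prime $\PP$ of $K$ above $p$ divides $a$. It does so to the first power, and its residue field is $\mathbb F_p$. The prime $\p$ of $F$ below $\PP$ then also has residue field $\mathbb F_p$. On $\mathcal O_\p^\times$ the character $\xi_a$ equals $(\,\cdot\,/\PP)_\ell^{\pm1}$, which is therefore nontrivial. Hence $u$ divides $q_\xi$.

By (\ref{cond}), there are $O(H^\varepsilon)$ choices for $u$. There are $O(H^{m/2})$ choices for $v$, and $O(H^\varepsilon)$ ideals of norm $uv$. All conjugates of an element of $\mathcal A$ have absolute value $\ll H$ and $\gg H^{1-m}$. By Dirichlet's unit theorem, an ideal thus has $O(H^\varepsilon)$ generators in $\mathcal A$. Altogether there are $O(H^{m/2+3\varepsilon})$ choices for $a$, which proves (a).

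For (b), let $p\leq\N\p$ be the rational prime below $\p$. Since $p\nmid M$, the distribution of $a$ modulo $p\mathcal O_K$ is within $O(p/H)$ of the uniform distribution in total variation. The same is then true modulo $\p\mathcal O_K$. The proportion of non-units in $\mathcal O_K/\p\mathcal O_K$ is $O(1/\N\p)$. If $a$ is a unit there, then $\xi_a$ is unramified at $\p$, and since $\p$ is unramified in $K$,
$$(\chi\xi_a)(\p)=\chi(\p)\prod_{\PP\mid\p}\left(\frac a\PP\right)_\ell.$$
As a function of $a$, the product is a character of $(\mathcal O_K/\p\mathcal O_K)^\times$ of exact order $\ell$. Its $k$-th power has mean $\mathbf 1_{\ell\mid k}$, and (b) follows.
\end{proof}

\subsection{Proof of Proposition \ref{powers}}

\begin{proof}
Let $\chi\in\X(x)$. We first show that, for each fixed $\ell\geq2$,
\begin{equation}\label{multiples}
\sum_{j\geq1}\theta_{j\ell}(x,\chi)\ll_\ell x^{\sigma_0}(\log x)^2.
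\end{equation}
Take $H=\lceil x^3\rceil$. We compute $\mathbb E_a\,\psi(x,\chi\xi_a)$ in two ways.

When $\N\p^k\leq x$, we have $|\tr(B_\p^k)|\leq dx^\kappa$. The finitely many primes dividing $M$ therefore contribute $O(x^\kappa\log x)$. For the other primes we apply Lemma \ref{kummer}(b). Its error terms contribute
$$\ll x^\kappa\sum_{k\geq1}\sum_{\N\p^k\leq x}\left(\frac1{\N\p}+\frac xH\right)\log\N\p\ll x^\kappa(\log x)^2.$$
Hence
\begin{equation}\label{first}
\mathbb E_a\,\psi(x,\chi\xi_a)=\sum_{j\geq1}\theta_{j\ell}(x,\chi)+O_\ell\bigl(x^\kappa(\log x)^2\bigr).
\end{equation}

On the other hand, (\ref{cond}) shows that every $\chi\xi_a$ lies in $\X(Q)$, where $Q\ll xH^m\leq H^{4m/3}$. By Lemma \ref{kummer}(a) and (\ref{Zsum}),
$$\mathbb E_a\,Z(\chi\xi_a)\ll H^{-m/3}Q^{1/8}\ll H^{-m/6}\leq x^{-1/2}.$$
Since $Q$ is bounded by a fixed power of $x$, Lemma \ref{explicit} applies and gives
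$$\mathbb E_a\,|\psi(x,\chi\xi_a)|\ll_\ell x^{\sigma_0}(\log x)^2+x^{1/2}.$$
Comparison with (\ref{first}) proves (\ref{multiples}).

Now put $k_0=n^2+1=2/(1-\kappa)$. For $k>k_0$, the trivial bound is
$$\theta_k(x,\chi)\ll x^{\kappa+1/k}\leq x^{(1+\kappa)/2}\leq x^{\sigma_0}.$$
Only $O(\log x)$ of these sums are nonempty, so $\sum_{k>k_0}|\theta_k(x,\chi)|\ll x^{\sigma_0}\log x$. For $2\leq\ell\leq k_0$, (\ref{multiples}) gives
$$|\theta_\ell(x,\chi)|\leq\sum_{k>\ell}|\theta_k(x,\chi)|+O\bigl(x^{\sigma_0}(\log x)^2\bigr).$$
The proposition follows by descending induction from $\ell=k_0$ to $\ell=2$.
\end{proof}

\section{The Main Theorems}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
By Lemma \ref{explicit} and Proposition \ref{powers}, for $\chi\in\X(x)$ we have
\begin{equation}\label{primes}
\theta_1(x,\chi)-e_\chi x\ll x^{\sigma_0}(\log x)^2+\sum_{\rho\in\ZZ(\chi)}\frac{x^\beta}{1+|\gamma|}.
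\end{equation}
Take $\delta=(1-\sigma_0)/3$. Multiply by $q_\chi^{-1/2}$ and sum over the $O(x^{2\delta})$ characters in $\X(x^\delta)$. The first term contributes $O(x^{1-\delta}(\log x)^2)$.

For $j\geq0$, consider the pairs $(\chi,\rho)$ with $2^j\leq q_\chi(1+|\gamma|)<2^{j+1}$. There are $O(2^{j/4})$ of them by Lemma \ref{zeros}(a). Each satisfies $q_\chi^{-1/2}(1+|\gamma|)^{-1}\leq2^{-j/2}$. Lemma \ref{zeros}(b), with $\varepsilon=1/(8A)$, gives
$$x^\beta\leq x\exp\bigl(-c\,2^{-(j+1)\varepsilon}\log x\bigr)\ll_A 2^{j/8}\frac{x}{(\log x)^A}.$$
These pairs thus contribute $O_A(2^{-j/8}x(\log x)^{-A})$. Summing over $j$ proves the theorem.
\end{proof}

\begin{cor}\label{indicator}
For every $A>0$,
$$\sum_{\N\p\leq x}\tr(A_\p^2)\log\N\p=\nu(\pi)\,x+O_A\left(\frac{x}{(\log x)^A}\right).$$
\end{cor}

\begin{proof}
Take $\eta=1$ and use $\tr(A_\p^2)=\tr\Sym^2(A_\p)-\tr\wedge^2(A_\p)$.
\end{proof}

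\begin{cor}\label{BV}
Let $F=\Q$. For every $A>0$,
$$\sum_{q\leq x^\delta}\ \max_{(a,q)=1}\Biggl|\sum_{\substack{p\leq x\\p\equiv a\ (q)}}\tr(B_p)\log p-\frac{ex}{\varphi(q)}\Biggr|\ll_A\frac{x}{(\log x)^A},$$
where $q$ runs over the integers with no prime factor in $S$.
\end{cor}

\begin{proof}
Expand the congruence condition in characters modulo $q$, and replace each by the primitive character inducing it. This costs $O(x^\kappa\log x)$ for each $q$, which is acceptable since $\kappa+\delta<1$. By Lemma \ref{zeros}(c), only the trivial character can have $e_\chi\neq0$. A primitive character $\chi$ occurs with total weight
$$\sum_{q\leq x^\delta,\ q_\chi\mid q}\frac1{\varphi(q)}\ll\frac{\log x}{\varphi(q_\chi)}\ll q_\chi^{-1/2}\log x.$$
Now apply Theorem \ref{main} with $A+1$ in place of $A$.
\end{proof}

\subsection{Proof of Theorem \ref{euler}}

\begin{proof}
Since $\kappa<1$, for $\Re(s)\geq1$ we may write
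$$\log\Pi_x(s)=\sum_{k\geq1}\sum_{\N\p\leq x}\frac{\tr(B_\p^k)}{k\,\N\p^{ks}}.$$
The terms with $k>k_0$ are majorized by a constant times $\sum_\p\N\p^{-2}$. For $k\leq k_0$, the inner sum equals
$$\int_{3/2}^{x^k}\frac{d\theta_k(y)}{y^s\log y}.$$
By Theorem \ref{main} and Proposition \ref{powers}, the functions $\theta_1(y)-ey$ and $\theta_k(y)$, $k\geq2$, are $O(y/\log y)$. Integration by parts therefore gives
\begin{equation}\label{logprod}
\log\Pi_x(s)=e\int_{3/2}^x\frac{dy}{y^s\log y}+D(s)+o(1),
\end{equation}
uniformly on compact subsets of $\Re(s)\geq1$. Here $D$ is continuous on this half plane and holomorphic in its interior.

Another integration by parts shows that the integral in (\ref{logprod}) converges as $x\to\infty$, locally uniformly for $\Re(s)\geq1$, $s\neq1$. So $\Pi_x(s)$ converges as claimed. The limit equals $L(s)$ for $\Re(s)>2$. It then does so throughout, by analytic continuation and continuity.

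Suppose that $e=1$. As $z\to0^+$,
$$\int_{3/2}^\infty\frac{dy}{y^{1+z}\log y}=-\log z-\log\log\tfrac32-\gamma_0+o(1).$$
Hence the residue of $L(s)$ at $s=1$ is $\exp(D(1)-\log\log\frac32-\gamma_0)$. At $s=1$, the integral in (\ref{logprod}) is $\log\log x-\log\log\frac32$. The last assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{series}}

\begin{proof}
We use Littlewood's argument \cite[Theorem 14.2]{Tit}. Fix $\alpha\in\{\sigma_0,1\}$ and $\sigma\in(\alpha,2)$. Suppose that $|t|\geq5$ and that
\begin{equation}\label{disk}
L(s)\neq0\quad\text{for }|s-3-it|<3-\alpha.
\end{equation}
By (\ref{poly}) and the Borel--Carath\'eodory theorem, $\log L(s)\ll\log|t|$ on any smaller concentric disk of fixed radius. On the disk of radius $\frac12$ we have $\log L(s)\ll1$. The three circles theorem gives $\log L(\sigma+it)\ll(\log|t|)^{1-c}$ for some $c=c(\alpha,\sigma)>0$. Thus (\ref{disk}) implies that $L(\sigma+it)\ll_{\sigma,\varepsilon}|t|^\varepsilon$.

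For $\alpha=1$, condition (\ref{disk}) always holds, by Lemma \ref{zeros}(b). By (\ref{poly}) and the Phragm\'en--Lindel\"of principle, there is then a $\sigma_2\in(\sigma_0,1)$ with $L(\sigma_2+it)\ll(1+|t|)^{1/2}$. For $\alpha=\sigma_0$, Lemma \ref{zeros}(a) shows that (\ref{disk}) holds for all $5\leq|t|\leq T$ outside a set of measure $O(T^{1/8})$. Therefore
$$\int_{-T}^T|L(\sigma_2+it)|\,dt\ll_\varepsilon T^{1+\varepsilon}\qquad(T\geq1).$$

By (\ref{cutoff}), the sum in the theorem equals $\frac1{2\pi i}\int_{(3)}L(s)V(s)\,ds$. We move the contour to $\Re(s)=\sigma_2$. This is allowed, since $L(s)\ll|t|^{1/2}$ between the two lines for $|t|\geq5$. The residue at $s=1$ is $x\Res_{s=1}L(s)+O(1)$. By (\ref{Vbound}) and a dyadic decomposition, the new integral is $O_\varepsilon(x^{\sigma_2+\varepsilon})$. Any $\delta'$ with $0<\delta'<1-\sigma_2$ will therefore do.
\end{proof}

\section{The Asai Case}

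\subsection{Setup}

Now let $E/F$ be a quadratic extension, with nontrivial automorphism $\tau$ and quadratic character $\eta_{E/F}$. Let $\pi$ be a normalized cuspidal representation of $GL_n(\A_E)$, and let $\eta$ be as before. Fix a nontrivial character $\Psi$ of $\A_E/(E+\A_F)$. Enlarge $S$ so that $E/F$, $\pi$ and $\Psi$ are unramified outside it.

If $\p$ splits as $\PP\PP'$, set $B_\p=\eta(\p)A_\PP\otimes A_{\PP'}$. If $\p\mathcal O_E=\PP$ is prime, let $B_\p$ be the operator
$$u\otimes v\mapsto\eta(\p)\,(A_\PP v)\otimes u$$
on $\mathbb C^n\otimes\mathbb C^n$. Its trace is $\eta(\p)\tr(A_\PP)$. With this choice $d=n^2$, and $L(s,\chi)$ is the partial Asai $L$-function of $\pi$ twisted by $\eta\chi$. Define $L^\flat(s,\chi)$ by replacing $\eta$ with $\eta\eta_{E/F}$, and put $\pi_1=\pi^\tau$ and $\pi_2=\pi\otimes\eta_E$.

We need the holomorphy of these functions. Grbac and Shahidi \cite{GS} obtained it from the endoscopic classification for unitary groups. We include a short direct proof. It uses compactly supported functions in the Kirillov model, as Belt does in \cite[Lemma 2.3]{Belt}; see also \cite{BP}.

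Fix a place $v$ of $F$ and a character $\mu$ of $F_v^\times$. Let $U_n$ be the upper triangular unipotent group, and put $z_0=(0,\ldots,0,1)$. For $W$ in the smooth Whittaker model $\mathcal W(\pi_v,\Psi_v)$ and a Schwartz--Bruhat function $\Phi$ on $F_v^n$, Flicker's integral is
$$I(s,W,\Phi)=\int_{U_n(F_v)\backslash GL_n(F_v)}W(g)\Phi(z_0g)\mu(\det g)|\det g|^s\,dg.$$
It converges absolutely for $\Re(s)$ large.

\begin{lem}\label{flicker}
Given $s_0\in\mathbb C$, some finite sum $\sum_iI(s,W_i,\Phi_i)$ extends to an entire function which is nonzero at $s_0$.
\end{lem}

\begin{proof}
For $\Re(s)$ large, put
$$J(s,W)=\int_{U_{n-1}(F_v)\backslash GL_{n-1}(F_v)}W\begin{pmatrix}g&0\\0&1\end{pmatrix}\mu(\det g)|\det g|^{s-1}\,dg.$$
Let $G=SL_n(F_v)$, and let $P$ be the stabilizer of $z_0$ in $G$. Then $P$ is unimodular and $P\backslash G=F_v^n\setminus\{0\}$. With compatible measures,
$$I(s,W,\Phi)=\int_{P\backslash G}J(s,\pi_v(h)W)\,\Phi(z_0h)\,dh.$$
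For $f\in C_c^\infty(G)$, define $\Phi_f(z_0h)=\int_Pf(ph)\,dp$. Then $\Phi_f\in C_c^\infty(F_v^n\setminus\{0\})$ and $I(s,W,\Phi_f)=J(s,\pi_v(f)W)$.

Every $W_0\in\mathcal W(\pi_v,\Psi_v)$ is a finite sum $\sum_i\pi_v(f_i)W_i$ with $f_i\in C_c^\infty(G)$. This is clear at a finite place, and it is the Dixmier--Malliavin theorem \cite{DM} at an archimedean one. It is thus enough to find $W_0$ for which $J(s,W_0)$ is entire and nonzero at $s_0$.

Let $\bar B$ be the lower triangular subgroup of $GL_{n-1}$. Take a smooth function $\phi\geq0$ on $\bar B(E_v)$, with small compact support and $\phi(1)>0$. If $v$ splits, take $\phi$ to be a product of functions on the two factors. The Kirillov model contains the smooth equivariant functions of compact support modulo $U_{n-1}$ (see \cite{GK,Jac} and \cite[Proposition 2.4]{Belt}). So there is a $W_0$ whose restriction to $GL_{n-1}(E_v)$ is $ub\mapsto\Psi_v(u)\phi(b)$ on the open cell $U_{n-1}\bar B$, and is zero elsewhere.

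If $ub$ is $F_v$-rational, then so are $u$ and $b$, and $\Psi_v(u)=1$. Hence
$$J(s,W_0)=\int_{\bar B(F_v)}\phi(b)\mu(\det b)|\det b|^{s-1}\,db.$$
This is entire. It is nonzero at $s_0$ when the support of $\phi$ is small enough.
\end{proof}

\subsection{The Corresponding Theorems}

\begin{thm}\label{asai}
Theorems \ref{main}, \ref{euler} and \ref{series}, and Corollary \ref{BV}, hold for the twisted Asai $L$-function.
\end{thm}

\begin{proof}
It suffices to verify Proposition \ref{facts}. Let $\p$ be inert, and let the $\alpha_i$ be the eigenvalues of $A_\PP$. The eigenvalues of $\eta(\p)^{-1}B_\p$ are the $\alpha_i$ and the $\pm\sqrt{\alpha_i\alpha_j}$ with $i<j$. Since $\N\PP=\N\p^2$, part (a) at $\p$ follows from \cite{LRS}. The same list gives the identity of Euler factors in (c). Both statements are immediate at split primes.

By \cite{Fli} (see also \cite{BP}), for $\mu=\eta_v\chi_v$ and arbitrary local data, the product
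$$L(s,\chi)\prod_{v\in S_\chi}I(s,W_v,\Phi_v)$$
is the integral of a cusp form in $\pi$, twisted by $\eta\chi\circ\det$, against a mirabolic Eisenstein series on $GL_n(\A_F)$. With our normalizations, it is holomorphic apart from at most simple poles at $s=0$ and $s=1$. Apply Lemma \ref{flicker} at each $v\in S_\chi$. As $s_0$ is arbitrary, $s(s-1)L(s,\chi)$ is entire.

Extend $\eta\chi$ to a unitary idele class character $\omega$ of $E$. Up to finitely many Euler factors, $L(s,\chi)$ is the Langlands--Shahidi $L$-function of $\pi\otimes\omega$ for the Siegel parabolic subgroup of $U(n,n)$. It therefore has finite order \cite{GL} and does not vanish at $s=1$ \cite[Theorem 5.1]{Sh81}. The same arguments apply to $L^\flat(s,\chi)$, which proves (b).

Finally, the functional equation holds with the Artin factors of the Asai representation at all places \cite{BP}. Twisting $\pi_v$ by $\omega_v$ twists that representation by $\eta_v\chi_v$. This gives (d).
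\end{proof}

Let $e^+$ and $e^-$ be the values of $e$ for $\eta=1$ and $\eta=\eta_{E/F}$. If $\pi^\tau\simeq\tilde\pi$, exactly one of them is $1$. Otherwise both are $0$. When we subtract the two prime number theorems, the split primes cancel, and we obtain the following.

\begin{cor}
For every normalized cuspidal representation $\pi$ of $GL_n(\A_E)$ and every $A>0$,
$$\sum_{\substack{\N\p\leq x\\ \p\ \mathrm{inert}}}\tr(A_{\p\mathcal O_E})\log\N\p=\frac{e^+-e^-}{2}\,x+O_A\left(\frac{x}{(\log x)^A}\right).$$
\end{cor}

\end{document}
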